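\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fscr}{\mathscr{F}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\outdeg}{out}
\DeclareMathOperator{\indeg}{in}
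\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Random Eulerian circuits scale to Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $d\geq 3$, a uniformly random Eulerian circuit of the bidirected discrete torus converges under diffusive scaling to Brownian motion, with the same diffusion matrix as simple random walk. Such a circuit is a Hamiltonian cycle of an oriented lattice, so this verifies Flory's ideality hypothesis for a self-avoiding, space-filling polymer in three dimensions. The proof rests on the stationarity of the last-exit tree from the perspective of the walker, applied both to the torus and to the graph of edges not yet used.
\end{abstract}

\maketitle

\section{A walker that uses every edge once}\label{section: intro}

Replace each edge of the torus $(\Z/N\Z)^3$ by two one-way streets, one in each direction. A walker leaves the origin, travels along every street exactly once, and finishes where it began. Among all such routes, choose one uniformly at random. We will show (see Theorem~\ref{theorem: main} below) that, with space scaled by $N$ and time by $N^2$, the route converges to a Brownian motion.

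This route is a \emph{uniform Eulerian circuit}. In 1996 Aldous posed the problem of describing its behavior on the torus; see Aldous and Yu~\cite{AY14}. The circuit is also a model of a dense polymer, since it fills the lattice without repeating an edge. Flory's \emph{ideality hypothesis}~\cite{Flo49,dG79} predicts that self-avoidance in a dense three-dimensional polymer is screened by the surrounding monomers, so that a long piece of the chain looks like a random walk.

Our starting point is the work of Chan, Greco, Levine, and Li~\cite{CGLL21} on random walks with local memory. The last exits of such a walk form a tree oriented toward the walker. They show that the uniform spanning forest is consequently a \emph{native environment}, that is, stationary from the perspective of the walker. When the walk is elliptic and is a martingale, they deduce an invariance principle.

An Eulerian circuit has the same native environment, but it is neither elliptic nor a martingale. It has a drift at every vertex it has visited before, and in dimension three it returns to its own past at every scale. We will use the native environment to show that these drifts cancel.

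\subsection{Main results}

Fix $d\geq 3$. Let $\T:=(\Z/N\Z)^d$, with nearest neighbors joined by an oriented edge in each direction, and let $m:=2dN^d$ be the number of oriented edges. Let $\Pb$ be the uniform measure on walks from $0$ to $0$ that traverse every oriented edge exactly once. Extend the walk periodically, and let $X_k\in\Z^d$ be the sum of its first $k$ steps. We denote by $B(t)$ a Brownian motion in $\R^d$ with diffusion matrix $\frac1d I_d$.

\begin{theorem}\label{theorem: main}
Let $d\geq 3$, and let $n,N\to\infty$ in such a way that $n/N^2$ stays bounded. Then
\[ \frac{1}{\sqrt n}\,(X_{\lfloor nt\rfloor})_{t\geq 0}\ \Longrightarrow\ (B(t))_{t\geq0} \]
weakly in the Skorohod space $D_{\R^d}[0,\infty)$.
\end{theorem}

The theorem covers every length scale between the lattice spacing and the size of the torus. The diffusion matrix is exactly that of simple random walk.

To state the result for polymers, place a site at $\frac23x+\frac13y$ for each oriented edge $(x,y)$ of $\T$. Draw an oriented bond from the site of $(x,y)$ to the site of each $(y,z)$. This is the \emph{covering lattice} of $\T$ in the sense of Kasteleyn~\cite{Kas63}.

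\begin{corollary}\label{corollary: Flory}
Choose an oriented Hamiltonian cycle of the covering lattice uniformly at random, start it at a uniform site, and lift it to a path in $\R^d$ starting at $0$. This path satisfies the conclusion of Theorem~\ref{theorem: main}.
\end{corollary}

Our last result is in infinite volume. Sample the wired uniform spanning forest of $\Z^d$, all of whose trees are one-ended. As in~\cite{CGLL21}, orient the tree of $0$ toward $0$ and every other tree toward infinity. Start a walker at $0$. At each step it takes a uniformly chosen unused outgoing edge, except that the forest edge of a vertex is kept for last. We call this walk the \emph{uniform Eulerian trail} of $\Z^d$.

\begin{theorem}\label{theorem: infinite}
Let $d\geq 3$. The uniform Eulerian trail $(X^\infty_k)_{k\geq0}$ of $\Z^d$ almost surely never runs out of edges, and it is the limit in law of $(X_k)_{k\geq 0}$ as $N\to\infty$. Moreover,
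\[ \frac1{\sqrt n}\,(X^\infty_{\lfloor nt\rfloor})_{t\geq0}\ \overset{n\to\infty}{\Longrightarrow}\ (B(t))_{t\geq0}. \]
\end{theorem}

The convergence here is averaged over the forest and the choices of the walker.

We now sketch the proof of Theorem~\ref{theorem: main}. For a smooth function $f$ varying on scale $R=\sqrt n$, we want the sums of $\theta(x,y):=f(y)-f(x)-\Delta f(x)$ along the circuit to be nearly a martingale. Stop the circuit when it reaches a suitable sink, and condition on its first $k$ edges $e_0,\ldots,e_{k-1}$. The native environment of the graph of \emph{unused} edges shows that all unused edges out of a vertex $x$ have the same chance $p(x)$ of being traversed before the walk stops. Since $\theta$ sums to zero at each vertex,
\begin{equation}\label{equation: sketch}
\Eb\Big[\sum_{j\geq k}\theta(e_j)\ \Big|\ e_0,\ldots,e_{k-1}\Big]=-\sum_{j<k}p(X_j)\,\theta(e_j).
\end{equation}

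We need to replace $p$ by a constant in \eqref{equation: sketch}. When $d=3$, the sum has $R^2$ terms, $\theta$ has size $1/R$, and $p$ should vary by about $1/R$. A bound by absolute values is therefore not enough. The required cancellation comes from a second use of the native environment, which gives a concentration inequality for sums along the circuit. To exploit it we need $p$ to have small Dirichlet energy, and this could fail if the used edges formed a wall. A path of length $R^2$ has enough edges to build a wall of diameter $R$ in three dimensions, so we must also show that it does not do so.

\subsection{Other related work}

\subsubsection{} Given the cyclic order of exits at each vertex, an Eulerian circuit is a \emph{rotor walk}, or Eulerian walker~\cite{PDDK96,HLM08}. Priezzhev, Dhar, Dhar, and Krishnamurthy~\cite{PDDK96} observed that a rotor walk in a uniform spanning tree has the same Green function as random walk. Chan~\cite{Cha19} used this to prove transience in the wired spanning forest. Lemma~\ref{lemma: fair} is their identity, applied to the unused edges, and \eqref{equation: telescoping} is a form of the weight function argument of Holroyd and Propp~\cite{HP10}. Independent rotors on $\Z^2$ behave very differently: Bou-Rabee and Peres~\cite{BP26} recently proved that the range at time $t$ has diameter of order $t^{1/3}$.

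\subsubsection{} Kasteleyn~\cite{Kas63} counted Hamiltonian cycles of covering lattices by means of spanning trees. In the plane, the non-crossing version of his model is the uniform spanning tree Peano curve, which converges to $\mathrm{SLE}_8$~\cite{LSW04}. In three dimensions, random walk statistics for dense polymers and fully packed loops are supported by simulations~\cite{LBG04} and by field theory~\cite{NCSOS11}. We know of no earlier proof of a Brownian scaling limit for a uniform Hamiltonian cycle on a three-dimensional lattice.

\subsubsection{} Our proof that there are no walls adapts the sprinkling argument of Benjamini and Tassion~\cite{BT17}, who merge the clusters of an everywhere percolating graph over a sequence of annuli. We have no independent sprinkling, and we replace it by a local surgery performed conditionally on an auxiliary forest. The idea of controlling a divergence-free drift through an $H_{-1}$ norm, which lies behind \S\ref{section: martingale}, is familiar from random walks in doubly stochastic environments; see Kozma and T\'oth~\cite{KT17}.

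\subsection{Outline}
In \S\ref{section: circuits} we describe the native environment of a circuit and the function $p$. In \S\ref{section: concentration} we prove the concentration inequality. In \S\ref{section: walls} we rule out walls. In \S\ref{section: martingale} we estimate the right side of \eqref{equation: sketch}. In \S\ref{section: CLT} we prove the main results, and in \S\ref{section: remarks} we list some questions.

\section{Circuits and their last-exit trees}\label{section: circuits}

Digraphs in this paper are finite, have no loops, and may have parallel edges. Connectivity and distance in a digraph always ignore orientations. We identify an undirected graph with the digraph that has both orientations of each edge. An oriented edge $e$ has tail $e^-$ and head $e^+$, and we write
\[ \nabla_e u:=u(e^+)-u(e^-),\qquad \Ec_D(u):=\sum_{e\in D}(\nabla_e u)^2 . \]
We denote by $t_r(D)$ the number of spanning trees of $D$ oriented toward $r$. By the matrix-tree theorem, $t_r(D)$ is the determinant of the Laplacian
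\[ Lu(x):=-\sum_{e:\,e^-=x}\nabla_eu \qquad (x\neq r), \]
acting on functions that vanish at $r$. The same holds with edge weights. The constants $c,C>0$ depend only on $d$ unless stated otherwise.

An \emph{Eulerian trail} is a walk that uses each oriented edge exactly once.

\begin{theorem}[BEST theorem~\cite{AEB51}]\label{theorem: BEST}
Let $D$ be a digraph with $\outdeg-\indeg=\one_y-\one_r$, in which no vertex other than $r$ is isolated. Record, for an Eulerian trail from $y$ to $r$, the order in which it uses the outgoing edges of each vertex. This is a bijection onto those families of orders whose last edges at the vertices $x\ne r$ form a spanning tree oriented toward $r$. In particular, the number of such trails is
\begin{equation}\label{equation: BEST}
t_r(D)\,\outdeg(r)!\,\prod_{x\neq r}(\outdeg(x)-1)!\,.
\end{equation}
\end{theorem}

Let $D$ be connected, with $\outdeg=\indeg$. A \emph{circuit} of $D$ is a closed Eulerian trail, considered up to rotation. We denote by $[e,e')$ the stretch of the circuit that starts with $e$ and stops just before $e'$; this is the whole circuit if $e=e'$.

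\begin{definition}[Mechanism and rotors]
The \emph{mechanism} of a circuit is the family of cyclic orders that it induces on the outgoing edges of the vertices. For an edge $e$, the \emph{rotor} $\rho^e(x)$ is the last outgoing edge of $x$ that the circuit uses before $e$.
\end{definition}

The next lemma is the native environment of~\cite{CGLL21} in the finite form that we need; compare~\cite{HLM08}.

\begin{lemma}[Native environment]\label{lemma: native}
Condition a uniform circuit of $D$ on its mechanism. Then, for every edge $e$, the rotors $(\rho^e(x))_{x\neq e^-}$ form a uniform spanning tree oriented toward $e^-$.
\end{lemma}

\begin{proof}
Read the circuit starting from $e$, and apply Theorem~\ref{theorem: BEST} with $y=r=e^-$. A linear order is the same as a cyclic order together with a last element. At $e^-$ the last element must be the predecessor of $e$. Hence the circuits with a given mechanism are in bijection with the trees.
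\end{proof}

A function $\theta$ on oriented edges is \emph{centered} if it sums to zero over the outgoing edges of each vertex. Given the mechanism, a centered function can be written as $\theta(f)=g(f)-g(f')$, where $f'$ is the predecessor of $f$ at $f^-$. We can choose $g$ so that $|g(f)|$ is at most the sum of $|\theta|$ over the outgoing edges of $f^-$. Traversing $f$ moves one rotor from $f'$ to $f$, so
\begin{equation}\label{equation: telescoping}
\sum_{f\in[e,e')}\theta(f)=W(\rho^{e'})-W(\rho^{e}),\qquad\text{where } W(\rho):=\sum_x g(\rho(x)).
\end{equation}

\begin{lemma}\label{lemma: fair}
Let $H$ be a digraph that has an Eulerian trail from $y$ to $s\neq y$. Choose such a trail uniformly, and stop it at its first visit to $s$. Then the probability that the stopped trail uses an edge $e$ depends only on $e^-$.
\end{lemma}

\begin{proof}
Add an edge $e_*$ from $s$ to $y$, so that the trail becomes a uniform circuit. Condition on its mechanism, and let $e'$ be the successor of $e_*$ at $s$. The stopped trail is $[e_*,e')$ with $e_*$ removed. Let $f_1,f_2$ be edges with a common tail other than $s$, and apply \eqref{equation: telescoping} to $\theta=\one_{f_1}-\one_{f_2}$. By Lemma~\ref{lemma: native}, the rotors $\rho^{e_*}$ and $\rho^{e'}$ have the same law away from $s$. The sum therefore has mean zero. Edges with tail $s$ are never used.
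\end{proof}

We denote the probability in Lemma~\ref{lemma: fair} by $p(e^-)$, and we set $p(s):=0$.

\begin{lemma}\label{lemma: energy}
If $\varphi:[0,1]\to\R$ is nondecreasing and $1$-Lipschitz, then
\[ \Ec_H(\varphi\circ p)\leq 2\,(\varphi(1)-\varphi(0)). \]
\end{lemma}

\begin{proof}
We may assume that $\varphi(0)=0$. At a vertex $x\neq s$, the number of departures of the stopped trail minus the number of arrivals is $\one_y(x)$. Take expectations, multiply by $\varphi(p(x))$, and sum over $x$ to get
\[ \sum_{e\in H}p(e^-)\big[\varphi(p(e^-))-\varphi(p(e^+))\big]=\varphi(p(y))\leq\varphi(1). \]
Let $\Psi(\alpha):=\int_0^\alpha a\varphi'(a)\,da$. Since $\outdeg-\indeg=\one_y-\one_s$ in $H$,
\[ \sum_{e\in H}\big[\Psi(p(e^-))-\Psi(p(e^+))\big]=\Psi(p(y))\geq0. \]
Subtract the second display from the first. The term of an edge with $p(e^-)=\alpha$ and $p(e^+)=\beta$ is
\[ \int_\beta^\alpha(\alpha-a)\varphi'(a)\,da\ \geq\ \int_\beta^\alpha(\varphi(\alpha)-\varphi(a))\varphi'(a)\,da=\tfrac12(\varphi(\alpha)-\varphi(\beta))^2 .\qedhere \]
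\end{proof}

\section{Concentration along the circuit}\label{section: concentration}

We write $|\cdot|$ for the $\ell^\infty$ distance from $0$, and $\Lambda(x,r)$ for the corresponding ball. For $u:\T\to\R$, let $\Delta u(x)$ be the average of $u$ over the neighbors of $x$ in $\T$, minus $u(x)$. The mean zero solution of $\Delta\Gc=N^{-d}-\one_0$ satisfies the standard bound
\begin{equation}\label{equation: Green}
|\Gc(x)|\leq C(1+|x|)^{2-d}.
\end{equation}
In particular, all effective resistances in $\T$ are at most $C$.

In Lemma~\ref{lemma: fair} the sink must be the endpoint of the trail. We want a sink far from the origin, so we change the graph slightly.

\begin{definition}[Auxiliary circuit]
Fix $s\in\T$ with $|s|\geq N/4$, and let $G$ be $\T$ with one extra undirected edge $\{0,s\}$. Let $\Qb$ be the law of a uniform circuit of $G$. We list its edges as
\[ (s,0),\ e_0,\ e_1,\ \ldots,\ e_m, \]
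and we write $Y_k:=e_k^-$ and $\tau:=\min\{k: Y_k=s\}$.
\end{definition}

We work under $\Qb$ until \S\ref{section: CLT}, and all estimates are uniform in $N$ and $s$.

\begin{lemma}\label{lemma: concentration}
Let $\theta$ be a centered function on $G$, and let $e,e'$ be oriented edges. Then, for all $t>0$,
\[ \Qb\bigg[\Big|\sum_{f\in[e,e')}\theta(f)\Big|\geq t\bigg]\leq C\exp\bigg(-c\min\Big\{\frac{t^2}{\|\theta\|_2^2},\frac{t}{\|\theta\|_\infty}\Big\}\bigg). \]
\end{lemma}

\begin{proof}
Condition on the mechanism, and let $g$ be as in \eqref{equation: telescoping}. Then $\|g\|_2\leq C\|\theta\|_2$ and $\|g\|_\infty\leq C\|\theta\|_\infty$. Let $T_r$ be a uniform spanning tree of $G$ oriented toward $r$, and let $W_r:=\sum_{f\in T_r}g(f)$. We claim that, for all vertices $r,r'$ and all $|\lambda|\leq1/\|g\|_\infty$,
\begin{equation}\label{equation: subgaussian}
\Eb\, e^{\lambda(W_r-\Eb W_r)}\leq e^{C\lambda^2\|g\|_2^2}\qquad\text{and}\qquad |\Eb W_r-\Eb W_{r'}|\leq C\|g\|_2 .
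\end{equation}
The rotor at the root contributes at most $\|g\|_\infty$ to $W$. The lemma then follows from \eqref{equation: subgaussian}, \eqref{equation: telescoping}, Lemma~\ref{lemma: native}, and Markov's inequality. (The stated bound is trivial for $t=O(\|\theta\|_2)$, so shifts of that size are harmless.)

Let $L$ be the Laplacian of $G$ with root $r$, and give the functions that vanish at $r$ the inner product $\langle u,Lv\rangle$. Let $v_x^r:=L^{-1}\one_x$, with $v_r^r:=0$. The squared norm of $v^r_x$ is the effective resistance between $x$ and $r$, so it is at most $C$. For a function $\beta$ on oriented edges, the matrix-tree theorem gives
\begin{equation}\label{equation: determinant}
\Eb\prod_{f\in T_r}(1+\beta(f))=\det(I+M),\qquad Mu:=-\sum_f\beta(f)\,(\nabla_fu)\,v^r_{f^-}.
\end{equation}
The operator $M$ is the composition of the map $u\mapsto(\nabla_fu)_f\in\ell^2$, of norm $\sqrt2$, with the map $\one_f\mapsto-\beta(f)v^r_{f^-}$. Hence its Hilbert--Schmidt norm satisfies $\|M\|_{\mathrm{HS}}\leq C\|\beta\|_2$. Comparing the terms of \eqref{equation: determinant} that are linear in $\beta$, we get
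\[ \tr M=\sum_f\beta(f)\Pr[f\in T_r],\qquad \Pr[f\in T_r]=-\nabla_fv^r_{f^-}. \]
Apply the inequality $a\leq e^{a-1}$ to the eigenvalues of $(I+M)^*(I+M)$ to get
\[ \det(I+M)\leq\exp\big(\tr M+\tfrac12\|M\|_{\mathrm{HS}}^2\big). \]
Now take $\beta=e^{\lambda g}-1$. Since $\beta\leq\lambda g+\lambda^2g^2$ and $|\beta|\leq2|\lambda g|$, this proves the first part of \eqref{equation: subgaussian}.

The function $v_x^r-v_x^{r'}-v_{r'}^r$ is harmonic on all of $G$, so it is constant. Therefore
\[ \Pr[f\in T_r]-\Pr[f\in T_{r'}]=-\nabla_fv^r_{r'}. \]
The right side has $\ell^2$ norm at most $C$, which proves the second part.
\end{proof}

One consequence is that every stretch of the circuit is spread evenly over the torus. For a probability measure $\nu$ on $\T$, let
\[ \kappa(\nu):=\max_x\sum_y\nu(y)(1+|x-y|)^{2-d}\leq 1. \]

\begin{lemma}\label{lemma: equidistribution}
For all oriented edges $e,e'$ and all $t>0$,
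\[ \Qb\bigg[\Big|\sum_{f\in[e,e')}\big(\nu(f^-)-N^{-d}\big)\Big|\geq t\bigg]\leq C\exp\Big(-c\,\frac{\min\{t,t^2\}}{\kappa(\nu)}\Big). \]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(\nu)$ and $u:=\Gc*\nu$. Then $\|u\|_\infty\leq C\kappa$ by \eqref{equation: Green}, and $\Ec_\T(u)=4d\langle u,\nu-N^{-d}\rangle\leq C\kappa$. Let $\theta(f)$ be $\nabla_fu$ minus its average over the outgoing edges of $f^-$ in $G$. Then $\theta$ is centered, and both $\|\theta\|_2^2$ and $\|\theta\|_\infty$ are at most $C\kappa$. We have
\[ \theta(f)=\nabla_fu+\nu(f^-)-N^{-d}, \]
up to an error $O(\kappa)$ on the $4d+2$ edges with tail $0$ or $s$. The gradients telescope along $[e,e')$ to $O(\kappa)$. Now apply Lemma~\ref{lemma: concentration}.
\end{proof}

\section{The used edges do not form walls}\label{section: walls}

Let $H_k$ be the digraph formed by the unused edges $e_k,\ldots,e_m$ and their endpoints. In this section we show that $H_k$ is locally well connected.

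\begin{definition}[Regular vertex]
A vertex $x\in\T$ is \emph{$\ell$-regular} for $H$ if $\Lambda(x,\ell-1)$ contains a vertex of $H$, and any two vertices of $H$ in $\Lambda(x,\ell)$ are connected in $H$ inside $\Lambda(x,3\ell)$.
\end{definition}

\begin{proposition}\label{proposition: walls}
Let $2\leq\ell\leq N/100$, and let $x,y\in\T$ with $|x|>4\ell$ and $|x-s|>4\ell$. Then
\[ \Qb\big[\exists\, k\leq m/2:\ Y_k=y\text{ and $x$ is not $\ell$-regular for }H_k\big]\leq Ce^{-c\log^2\ell}. \]
\end{proposition}

We build toward the proof with two deterministic lemmas. The first will let us connect the used edges and the unused edges of a box at the same time. The second bounds the cost of doing so.

\subsection{Two deterministic lemmas}

\begin{lemma}\label{lemma: coloring}
The edges of $\Z^d$ can be colored red and blue so that, in every box that is a union of cubes $4z+\{0,1,2,3\}^d$, each color forms a connected spanning subgraph.
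\end{lemma}

\begin{proof}
It suffices to color one cube, since we can use both colors between any two adjacent cubes. Color direction $1$ red and direction $2$ blue. Color an edge in any other direction red if $x_1+x_2$ is even, and blue otherwise. The red components are the slices $\{x_2=j\}$, and the blue components are the slices $\{x_1=i\}$.

For $(i,j)=(0,0),(1,1),(2,3)$, recolor one edge of the slice $\{x_2=j\}$ that joins $x_1=i$ to $x_1=i+1$. For $(j,i)=(0,1),(1,2),(2,0)$, recolor one edge of the slice $\{x_1=i\}$ that joins $x_2=j$ to $x_2=j+1$. Since $d\geq3$, each of these edges lay on a cycle of its old color. Each slice loses at most one edge, so it stays connected. The recolored edges join the slices of their new color.
\end{proof}

We write $D+xz$ for the digraph $D$ with the two edges $(x,z)$ and $(z,x)$ added.

\begin{lemma}\label{lemma: adding}
Let $D$ be a connected digraph with an Eulerian trail ending at $r$, and let $x$ be a vertex of $D$.
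\begin{enumerate}
\item If $z$ is a new vertex, then $t_r(D+xz)=t_r(D)$.
\item If $z$ is another vertex of $D$, then $t_r(D+xz)=(1+\Rc_D(x,z))\,t_r(D)$, where $0\leq\Rc_D(x,z)\leq2\dist_D(x,z)$.
\item Suppose that $\widehat D$ is obtained by adding pairs of opposite edges between vertices of $D$, and that $\Ec_{\widehat D}\leq a\,\Ec_D$ with $a\geq1$. Then $\Rc_{\widehat D}\leq a\,\Rc_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the new vertex must point to $x$, and so $x$ cannot point to it.

For $u$ vanishing at $r$, the Laplacian of $D$ satisfies
\begin{equation}\label{equation: form}
\langle u,Lu\rangle=\tfrac12\Ec_D(u)+\tfrac12\sum_{v\neq r}(\outdeg(v)-\indeg(v))\,u(v)^2,
\end{equation}
and the last sum is nonnegative. Let $\chi$ be $\one_x-\one_z$ restricted to the vertices other than $r$. Adding $xz$ changes $L$ by $\chi\chi^\top$, so the identity in (ii) holds with $\Rc=\langle\chi,L^{-1}\chi\rangle$. For $u=L^{-1}\chi$ we have $\Rc=u(x)-u(z)$ and
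\[ \Rc=\langle u,Lu\rangle\geq\tfrac12\Ec_D(u)\geq\frac{\Rc^2}{2\dist_D(x,z)}. \]
This proves (ii).

Write $L=L_1+L_2$, with $L_1$ symmetric and $L_2$ antisymmetric. The symmetric part of $L^{-1}$ is $(L_1+L_2^\top L_1^{-1}L_2)^{-1}$. Passing to $\widehat D$ leaves $L_2$ unchanged, and $L_1\leq\widehat L_1\leq aL_1$ by \eqref{equation: form}. Hence
\[ \widehat L_1+L_2^\top\widehat L_1^{-1}L_2\geq a^{-1}\big(L_1+L_2^\top L_1^{-1}L_2\big), \]
and (iii) follows by taking inverses.
\end{proof}

\subsection{Exhausted cells}

Fix $\ell,x,y$ as in Proposition~\ref{proposition: walls} for the rest of this section. We may assume that $\ell$ is large. The number of indices $k$ with $Y_k=y$ is deterministic and at most $2d+1$. It therefore suffices to treat one such $k$, chosen uniformly at random.

Let $\gamma:=\{e_0,\ldots,e_{k-1}\}$ and $H:=H_k$. The vertices of $\gamma$ are $y$ and the endpoints of its edges. The probability of a partition $\omega=(\gamma,H)$ is proportional to
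\begin{equation}\label{equation: weight}
\#\{\text{Eulerian trails of $\gamma$ from $0$ to $y$}\}\cdot\#\{\text{Eulerian trails of $H$ from $y$ to $s$}\}.
\end{equation}

Identify $\Lambda(x,4\ell)$ with a subset of $\Z^d$ centered at the origin, and color its edges as in Lemma~\ref{lemma: coloring}. Set
\[ K:=4\lceil(\log\ell)^{1/(d+1)}\rceil,\qquad h:=\lceil\log^2\ell\rceil,\qquad J:=\lceil2d\log_2\ell\rceil . \]
The \emph{cell} with index $z\in\Z^d$ is $Kz+\{0,\ldots,K-1\}^d$. Distances between cells refer to their indices. Two cells are \emph{adjacent} if their indices are nearest neighbors, and \emph{$*$-adjacent} if they are at $\ell^\infty$ distance $1$.

For $0\leq i\leq J$, let $V_i$ be the union of the cells with
\[ |z|\leq r_i:=\lfloor2\ell/K\rfloor-i\lfloor\sqrt\ell\rfloor . \]
Then $\Lambda(x,\ell)\subseteq V_J$ and $V_0\subseteq\Lambda(x,3\ell-1)$. We only consider cells in $V_0$. A cell is \emph{exhausted} if it contains no vertex of $H$.

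\begin{lemma}\label{lemma: exhausted}
The probability that $k\leq m/2$ and that some $*$-connected set of exhausted cells has diameter at least $h$ is at most $Ce^{-h}$.
\end{lemma}

\begin{proof}
Such a set contains cells $z_0,\ldots,z_{h-1}$ with $|z_i-z_0|=i$. There are at most $C\ell^d(2h+1)^{dh}\leq e^{Ch\log h}$ such sequences. Fix one, and let $\nu$ be the uniform measure on the union of its cells.

If a vertex $v$ is at distance at least $Kj$ from a cell, then the average of $(1+|v-\cdot|)^{-1}$ over that cell is at most $C/(K(1+j))$. At most $C(1+j)$ of our cells are within distance $Kj$ of $v$. It follows that $\kappa(\nu)\leq C\log h/(Kh)$.

If these cells are all exhausted and $k\leq m/2$, then the sum in Lemma~\ref{lemma: equidistribution} over $[(s,0),e_k)$ is at least $2d-(d+1)\geq1$. Since $e_k$ is an outgoing edge of $y$, this has probability at most $C\exp(-cKh/\log h)$. The lemma follows because $K/\log^2h\to\infty$.
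\end{proof}

\subsection{Surgery}

An undirected edge is \emph{pure} if both of its orientations lie in the same part of $\omega$, and \emph{closed} if both lie in $\gamma$. A \emph{domino} is the subgraph induced by two adjacent cells. A domino is \emph{good} if none of its blue edges is closed. By Lemma~\ref{lemma: coloring}, all vertices of a good domino belong to $H$ and are connected by $H$ inside the domino.

Let $\Hh$ be $H$ together with both orientations of every closed edge that lies in a good domino. Thus $\Hh$ and $H$ have the same vertices.

Fix $x_1,x_2\in\Lambda(x,\ell)$, and restrict to the event that both are vertices of $H$. We now reveal enough information to certify that every cell that is not exhausted is connected to the outside of $V_0$.

\begin{definition}[Witness]
Given $\omega$, choose a uniform vertex of $H$ in each cell that is not exhausted, independently, and let $S$ be the set of chosen vertices. Independently choose a uniform spanning tree of $\Hh$ oriented toward $s$. Let $F$ be the union of its paths from the vertices of $S\cup\{x_1,x_2\}$, each stopped when it first leaves $V_0$. The \emph{witness} is the pair $(S,F)$.
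\end{definition}

Write $t=t_s$, and let $t(\Hh;F)$ be the number of trees that contain $F$. For a possible value $(S,F)$ of the witness, the probability of $(\omega,S,F)$ is proportional to the product of \eqref{equation: weight} and
\begin{equation}\label{equation: witness}
\Pr[S\mid\omega]\cdot\frac{t(\Hh;F)}{t(\Hh)}.
\end{equation}

\begin{lemma}\label{lemma: surgery}
Condition on the witness, and let $U$ be a domino both of whose cells meet $S$. Condition further on the status (good or not) of any collection of dominoes that are vertex-disjoint from $U$. Then $U$ is good with probability at least
\[ q:=\exp(-CK^d\log K)=\ell^{-o(1)}. \]
\end{lemma}

\begin{proof}
In this proof $a\preceq b$ means $a\leq\exp(CK^d\log K)\,b$. Let $\omega$ be compatible with the conditioning, and suppose that $U$ is not good. Define $\omega'=(\gamma',H')$ by giving every pure red edge of $U$ to $\gamma$ and every pure blue edge of $U$ to $H$. All other edges are unchanged.

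This operation preserves $\outdeg-\indeg$ in both parts. Both $\gamma'$ and $H'$ connect all vertices of $U$ inside $U$. The domino $U$ becomes good, and good dominoes stay good. The set of exhausted cells does not change, and neither does the status of a domino disjoint from $U$. The map $\omega\mapsto\omega'$ is at most $2^{CK^d}$-to-one. It therefore suffices to show that
\[ \Pr[\omega,S,F]\preceq\Pr[\omega',S,F]. \]
The factorials in \eqref{equation: BEST} and the factor $\Pr[S\mid\omega]$ change by at most $e^{CK^d}$. By \eqref{equation: weight} and \eqref{equation: witness}, it remains to prove
\begin{equation}\label{equation: three}
t_y(\gamma)\preceq t_y(\gamma'),\qquad \frac{t(H)}{t(\Hh)}\preceq\frac{t(H')}{t(\Hh')},\qquad t(\Hh;F)\leq t(\Hh';F).
\end{equation}

Let $\gamma^+$ and $H^+$ be obtained from $\gamma$ and $H$ by adding all of their missing pure edges in $U$. The domino $U$ meets $\gamma$ because it contains a closed edge, and it meets $H$ by assumption. So in each case we can add the edges one at a time, each having an endpoint in the current digraph. Lemma~\ref{lemma: adding}(i,ii) then gives $t_y(\gamma)\leq t_y(\gamma^+)$.

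We can also obtain $\gamma^+$ from $\gamma'$ by adding at most $CK^d$ pairs of opposite edges, each between vertices at distance at most $2K^d$ in $\gamma'$. The same holds for $H^+$ and $H'$. In particular $\gamma'$ and $H'$ are connected, and Lemma~\ref{lemma: adding}(ii) gives
\begin{equation}\label{equation: plus}
t_y(\gamma^+)\preceq t_y(\gamma'),\qquad t(H^+)\preceq t(H').
\end{equation}
This proves the first inequality in \eqref{equation: three}.

Let $D$ be any of the intermediate digraphs between $H$ and $H^+$. The endpoints of each edge of $\Hh\setminus H$ are connected by $H$ inside a domino, so $\Ec_{D\cup\Hh}\leq CK^{2d}\Ec_D$ by the Cauchy--Schwarz inequality. By Lemma~\ref{lemma: adding}, adding the next edge multiplies $t(D\cup\Hh)$ by at most $CK^{2d}$ times the factor by which it multiplies $t(D)$. Hence
\begin{equation}\label{equation: ratio}
\frac{t(H^+\cup\Hh)}{t(\Hh)}\preceq\frac{t(H^+)}{t(H)}.
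\end{equation}

Since $U$ is good in $\omega'$ and good dominoes stay good, we have $H'\subseteq H^+\cup\Hh\subseteq\Hh'$. These three digraphs have the same vertices. Every further edge of $\Hh'$ lies in a domino that meets $U$ and is good in $\omega'$. There are at most $CK^d$ such edges, and their endpoints are at distance at most $2K^d$ in $H'$. So $t(\Hh')\preceq t(H^+\cup\Hh)$. Together with \eqref{equation: plus} and \eqref{equation: ratio}, this proves the second inequality in \eqref{equation: three}.

Finally, $\Hh\subseteq\Hh'$, and every vertex of $\Hh'$ has an oriented path to $s$. So every spanning tree of $\Hh$ oriented toward $s$ extends to one of $\Hh'$, and distinct trees have distinct extensions. This proves the third inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{proposition: walls}}

We will use the following theorem of Kesten~\cite{Kes86}; see also Tim\'ar~\cite{Tim13}. If $D\subset\Z^d$ is finite and $*$-connected, then the sites that are $*$-adjacent to $D$ and lie in the unbounded component of $\Z^d\setminus D$ form a connected set. We call this set the \emph{outer boundary} of $D$.

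\begin{proof}
By Lemma~\ref{lemma: exhausted} we may work on the event that every $*$-cluster of exhausted cells has diameter less than $h$. On this event $\Lambda(x,\ell-1)$ contains a vertex of $H$. The event is determined by $S$, and we condition on a witness for which it holds.

Let $\Gamma_i$ be the union of $F$ and all good dominoes contained in $V_0\setminus V_i$. Vertices that are connected in $\Gamma_i$ are connected in $H$ inside $\Lambda(x,3\ell)$. Let $a_i$ be the number of components of $\Gamma_i$ that contain a vertex of $F\cap V_i$. We claim that, given the status of all dominoes in $V_0\setminus V_i$,
\begin{equation}\label{equation: halving}
\Pr\big[a_{i+1}>\max\{1,a_i/2\}\big]\leq|V_0|\,(1-q)^{\lfloor\ell^{1/3}\rfloor}.
\end{equation}

Call a component of $\Gamma_i$ \emph{deep} if it contains a vertex of $F\cap V_{i+1}$. If there is at most one deep component, then $a_{i+1}\leq1$. Otherwise, let $\mathcal C$ be any deep component, and let $\mathcal C'$ be another. Each contains a path of $F$ that crosses $V_i\setminus V_{i+1}$, and these paths avoid exhausted cells.

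Choose $\lfloor\ell^{1/3}\rfloor$ radii between $r_{i+1}$ and $r_i$, at distance more than $10h$ from each other and from $r_i$ and $r_{i+1}$. Fix one of these radii $r$. The two paths visit cells $z$ and $z'$ with $|z|=|z'|=r$. Join $z$ to $z'$ by a chain of adjacent cells on this sphere.

Suppose that the chain meets a $*$-cluster $D$ of exhausted cells. Both $z$ and $z'$ lie in the unbounded component of the complement of $D$, since they lie on chains of diameter more than $h$ that avoid $D$. So the cell just before the first visit to $D$ and the cell just after the last visit both lie on the outer boundary of $D$. We reroute the chain along that boundary, which contains no exhausted cell.

Repeating this, we get a chain from $z$ to $z'$ that avoids exhausted cells and stays within distance $h+1$ of the sphere. We may assume that it has at least two cells, by adding a step along one of the two paths and back. Every cell of the chain contains a vertex of $S\subseteq F$. Hence two consecutive cells form a domino that contains both a vertex of $F$ in $\mathcal C$ and a vertex of $F$ outside $\mathcal C$.

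The dominoes obtained from different radii are vertex-disjoint, lie in $V_i\setminus V_{i+1}$, and are determined by the conditioning. By Lemma~\ref{lemma: surgery}, the probability that none of them is good is at most $(1-q)^{\lfloor\ell^{1/3}\rfloor}$. If one is good, then in $\Gamma_{i+1}$ the component $\mathcal C$ merges with another component counted by $a_i$. If this happens for every deep component, then $a_{i+1}\leq a_i/2$. This proves \eqref{equation: halving}.

Since $a_0\leq|V_0|\leq2^J$ and $q=\ell^{-o(1)}$, we get $a_J=1$ with probability at least $1-\exp(-\ell^{1/4})$. In that case $x_1$ and $x_2$ are connected in $H$ inside $\Lambda(x,3\ell)$. A union bound over $x_1$ and $x_2$ completes the proof.
\end{proof}

\section{An approximate martingale}\label{section: martingale}

In this section we show that the function $p$ in \eqref{equation: sketch} can be replaced by a constant, and we identify the constant. Let $\Fscr_k:=\sigma(e_j:j<k\wedge\tau)$, and let
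\[ w:=1-\tau/m . \]
Note that $0<w\leq1$, since the $2d$ outgoing edges of $s$ in $\T$ are still unused at time $\tau$.

We will use two standard inequalities for a function $u$ on a lattice cube $I$ of side $r$. Writing $u_I$ for the mean of $u$, they are
\begin{align}
\|u-u_I\|_2^2&\leq Cr^2\,\Ec_I(u), \tag{Poi}\label{equation: Poincare}\\
\|u\|_{2d/(d-2)}^2&\leq C\,\Ec_I(u)\qquad\text{if $u$ vanishes on at least half of $I$.} \tag{Sob}\label{equation: Sobolev}
\end{align}

\begin{proposition}\label{proposition: martingale}
Let $A\geq1$ and $1\leq R\leq AN$. Let $\Lambda\subseteq\T$ be a cube whose side is a power of two between $R/A$ and $\min\{AR,N/2\}$. Let $\theta$ be a centered function with $\|\theta\|_\infty\leq A/R$, supported on edges with tail in $\Lambda\setminus\{0,s\}$, and write $\Theta_k:=\sum_{j<k}\theta(e_j)$. If $\sigma\leq\tau\wedge AR^2$ is a stopping time with $|\Theta_\sigma|\leq A$, then
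\[ \Eb_\Qb\Big|\,\Eb_\Qb[\Theta_\tau\mid\Fscr_\sigma]-\Theta_\sigma\,\Eb_\Qb[w\mid\Fscr_\sigma]\,\Big|\leq C(d,A)\,R^{-1/40}. \]
\end{proposition}

\begin{proof}
In this proof constants may depend on $A$, and we may assume that $R$ is large. On the event $\{\sigma=\tau\}$ the quantity inside the absolute value is $\Theta_\sigma\tau/m=O(1/R)$. So we work on $\{\sigma<\tau\}$. Fix a small $\epsilon=\epsilon(d)>0$, and set
\[ \ell:=\lfloor R^\epsilon\rfloor,\qquad\delta:=R^{-2/5},\qquad H:=H_\sigma,\qquad\mu(x):=\sum_{j<\sigma:\ Y_j=x}\theta(e_j). \]
Then $|\mu(x)|\leq C/R$, $\sum_x|\mu(x)|\leq CR$, and $\mu(\Lambda)=\Theta_\sigma$.

\smallskip
\emph{Step 1: A likely event.} Consider the following conditions, both determined by $\Fscr_\sigma$.
\begin{enumerate}
\item Every $x$ within distance $10\ell$ of $\Lambda$ with $|x|,|x-s|>4\ell$ is $\ell$-regular for $H$.
\item Every dyadic subcube $I$ of $\Lambda$, of side $r$, satisfies $|\mu(I)|\leq R^{\epsilon-1}r^{d/2}$.
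\end{enumerate}
The vertex $Y_\sigma$ is within distance $AR^2$ of the origin, so the number of possible values of $Y_\sigma$ and $e_\sigma$ is polynomial in $R$. Also $AR^2\leq m/2$ and $\ell\leq N/100$. Apply Proposition~\ref{proposition: walls} for (i). For (ii), apply Lemma~\ref{lemma: concentration} to the restriction of $\theta$ to edges with tail in $I$. A union bound shows that the probability that (i) or (ii) fails decays faster than any power of $R$. Since $|\Theta_\tau|\leq CR^{d-1}$, we may assume that both conditions hold.

\smallskip
\emph{Step 2: The function $p$.} Given $\Fscr_\sigma$, the rest of the circuit is a uniform Eulerian trail of $H$ from $Y_\sigma$ to $s$. Let $p$ be the function of Lemma~\ref{lemma: fair}. Since $\theta$ is centered, its sum over the outgoing edges of $x$ in $H$ is $-\mu(x)$. In particular $\mu$ vanishes off the vertices of $H$, and
\begin{equation}\label{equation: exact}
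\Eb_\Qb[\Theta_\tau\mid\Fscr_\sigma]=\Theta_\sigma-\sum_{x\in H}p(x)\mu(x).
\end{equation}

We now extend $p$ to $\Lambda$. If $|x|,|x-s|>4\ell$, let $\iota(x)$ be a vertex of $H$ nearest to $x$. If $|x|\leq4\ell$, let $\iota(x):=\iota(x_0)$ for a fixed $x_0$ with $|x_0|=4\ell+1$. Define $\iota$ near $s$ in the same way, and set $\tilde p:=p\circ\iota$. Then $\tilde p=p$ at all but $C\ell^d$ vertices of $H$.

If $x,x'\in\Lambda$ are neighbors, then (i) shows that $\iota(x)$ and $\iota(x')$ are connected in $H$ inside $\Lambda(x,C\ell)$. (Near $0$ or $s$, apply (i) along a path on the sphere of radius $4\ell+1$.) Each connecting path can be taken of length at most $C\ell^d$, and each edge lies on at most $C\ell^d$ of these paths. The Cauchy--Schwarz inequality and Lemma~\ref{lemma: energy} give
\begin{equation}\label{equation: full energy}
\Ec_\Lambda(\varphi\circ\tilde p)\leq C\ell^{2d}\,(\varphi(1)-\varphi(0))
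\end{equation}
for every nondecreasing $1$-Lipschitz $\varphi$.

Let $b$ be a median of $\tilde p$ on $\Lambda$. Apply \eqref{equation: Sobolev} and \eqref{equation: full energy} to $\min\{(\tilde p-b)^+,t\}$ and to $-\min\{(b-\tilde p)^+,t\}$. For $0<t\leq1$ this gives
\[ \#\{x\in\Lambda:|\tilde p(x)-b|>t\}\leq C(\ell^{2d}/t)^{d/(d-2)}\leq C\ell^{6d}t^{-3}. \]
Let $\psi$ be $\tilde p-b$ truncated to $[-\delta,\delta]$. Integrating over $t>\delta$, and using \eqref{equation: full energy} once more, we get
\begin{equation}\label{equation: split}
\sum_{x\in\Lambda}|\tilde p(x)-b-\psi(x)|\leq C\ell^{6d}\delta^{-2},\qquad\Ec_\Lambda(\psi)\leq C\ell^{2d}\delta .
\end{equation}

\smallskip
\emph{Step 3: Cancellation.} Let $\mathcal D_r$ be the set of proper dyadic subcubes of $\Lambda$ of side $r$, and let $I^*$ be the parent of $I$. Then
\[ \sum_{x\in\Lambda}\psi(x)\mu(x)=\psi_\Lambda\Theta_\sigma+\sum_r\sum_{I\in\mathcal D_r}(\psi_I-\psi_{I^*})\,\mu(I). \]
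By \eqref{equation: Poincare} we have $\sum_{I\in\mathcal D_r}(\psi_I-\psi_{I^*})^2\leq Cr^{2-d}\Ec_\Lambda(\psi)$.

We bound $\sum_I\mu(I)^2$ in two ways: by $\max_I|\mu(I)|\cdot\sum_x|\mu(x)|$, and by $|\mathcal D_r|\cdot\max_I\mu(I)^2$. With (ii), these give
\[ r^{2-d}\sum_{I\in\mathcal D_r}\mu(I)^2\leq CR^{2\epsilon}\min\big\{r^{2-d/2},\,(R/r)^{d-2}\big\}\leq CR^{2\epsilon+1/3}. \]
(For $d\geq4$ the minimum is at most $1$. For $d=3$ it is largest at $r=R^{2/3}$.) The Cauchy--Schwarz inequality on each of the $O(\log R)$ scales now yields
\[ \Big|\sum_{x\in\Lambda}\psi(x)\mu(x)\Big|\leq C\delta+C\ell^d\delta^{1/2}R^{\epsilon+1/6}\log R\leq CR^{-1/30+(d+2)\epsilon}. \]
The remainder $\tilde p-b-\psi$ contributes at most $C\ell^{6d}\delta^{-2}/R\leq CR^{-1/5+6d\epsilon}$, by \eqref{equation: split}. Replacing $p$ by $\tilde p$ costs $C\ell^d/R$. For $\epsilon$ small enough, \eqref{equation: exact} therefore becomes
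\begin{equation}\label{equation: constant}
\Eb_\Qb[\Theta_\tau\mid\Fscr_\sigma]=(1-b)\,\Theta_\sigma+O(R^{-1/40}).
\end{equation}

\smallskip
\emph{Step 4: The value of $b$.} Let $\tau_\Lambda$ be the number of $j<\tau$ with $Y_j\in\Lambda$. All but $CR^2$ vertices of $\Lambda$ have exactly $2d$ outgoing edges in $H$. Hence, by \eqref{equation: split},
\[ \Eb_\Qb[\tau_\Lambda\mid\Fscr_\sigma]=2d\sum_{x\in\Lambda}\tilde p(x)+O(R^2+\ell^d)=2d|\Lambda|\,(b+O(\delta)). \]
The uniform measure $\nu$ on $\Lambda$ has $\kappa(\nu)\leq C/R$, and $e_\tau$ is an outgoing edge of $s$. So Lemma~\ref{lemma: equidistribution} gives
\[ \Eb_\Qb\Big|\frac{\tau_\Lambda}{2d|\Lambda|}-\frac\tau m\Big|\leq CR^{-1/2}. \]
Thus, on the event we are considering, $1-b$ differs from $\Eb_\Qb[w\mid\Fscr_\sigma]$ by $O(\delta)$ in $L^1$. Since $|\Theta_\sigma|\leq A$, the proposition follows from \eqref{equation: constant}.
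\end{proof}

\section{Functional CLT for Eulerian circuits}\label{section: CLT}

Proposition~\ref{proposition: martingale} says that $\Theta_k$ is nearly a martingale once $\Qb$ is weighted by $w$. We first prove the functional CLT for this weighted measure. We then return to $\Pb$ by using stationarity and the ergodicity of Brownian increments.

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
By passing to subsequences we may assume that $N/\sqrt n\to\lambda\in(0,\infty]$. If $\lambda<\infty$, let $R:=N/\lambda$ and $\Mb:=\R^d/\lambda\Z^d$. If $\lambda=\infty$, let $R:=\sqrt n$, and let $\Mb$ be the one-point compactification of $\R^d$. In both cases $R^2/n\to1$, so we may scale space by $R$ and time by $R^2$. For $z\in\Z^d$, let $[z]\in\Mb$ be $1/R$ times the representative of $z$ modulo $N$ in $(-N/2,N/2]^d$.

\smallskip
\emph{Step 1: Comparison of measures.} From now on $s$ is uniform on $\{|s|\geq N/4\}$, a set of at least $N^d/2$ vertices. Under $\Pb$ it is independent of the circuit.

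Given $s$ and the event $\{e_m=(0,s)\}$, the walk $e_0,\ldots,e_{m-1}$ has law $\Pb$. By \eqref{equation: BEST}, this event has $\Qb$-probability
\[ \frac{t_0(\T)}{2d\,t_0(G)}=\frac1{2d\,(1+\Rc_\T(0,s))}\geq c, \]
because $\Rc_\T$ is the effective resistance in $\T$. So we may regard $\Pb$ as a measure with $\Pb\leq C\Qb$.

Under $\Pb$, distinct vertices have distinct hitting times in $\{0,\ldots,m-1\}$. As $s$ is independent of the circuit, we get
\begin{equation}\label{equation: tau}
\Pb[\tau\leq AR^2]\leq CAR^2/N^d\to0,\qquad\Pb[w\leq\eta]\leq C\eta
\end{equation}
for all fixed $A\geq1$ and $\eta>0$. In particular $\Eb_\Qb w\geq c$. Define $d\widetilde\Qb:=w\,d\Qb/\Eb_\Qb w$, with expectation $\widetilde\Eb$. Then, for every event $E$ and every $\eta>0$,
\begin{equation}\label{equation: domination}
\Pb[E]\leq C\eta^{-1}\,\widetilde\Qb[E]+C\eta .
\end{equation}

\smallskip
\emph{Step 2: Convergence under $\widetilde\Qb$.} For $k\leq\tau$, let $Z_k\in\Z^d$ be the sum of the steps $e_0,\ldots,e_{k-1}$, where the extra edge counts as a zero step. After time $\tau$, let $Z$ continue as an independent simple random walk. Enlarge $\Fscr_k$ to include $s$ and $Z_0,\ldots,Z_k$.

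Let $f$ be a smooth function on $\Mb$, compactly supported in $\R^d$ if $\lambda=\infty$. Write $f_R(z):=f([z])$, which is a function on $\T$, and let
\[ M_k:=f_R(Z_k)-f_R(0)-\sum_{j<k}\Delta f_R(Z_j). \]
We claim that there is a $\widetilde\Qb$-martingale $M'$ such that, for every fixed $A$,
\begin{equation}\label{equation: approximation}
\sup_{\sigma}\ \widetilde\Eb\,|M_\sigma-M'_\sigma|\to0,
\end{equation}
where the supremum is over stopping times $\sigma\leq AR^2$.

By a partition of unity we may assume that $f$ is supported in a ball of radius at most $\min\{1,\lambda/20\}$. Set $\theta(e):=\nabla_ef_R-\Delta f_R(e^-)$ if $e^-\notin\{0,s\}$, and $\theta(e):=0$ otherwise. Then $\theta$ is centered, and $M_k=\Theta_k+O(1/R)$ for $k\leq\tau$. In particular $\Theta_k=O(1)$ for $k\leq\tau\wedge AR^2$. So Proposition~\ref{proposition: martingale} applies, with a larger constant in place of $A$. Define
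\[ M'_k:=\widetilde\Eb[\Theta_\tau/w\mid\Fscr_{k\wedge\tau}]+M_k-M_{k\wedge\tau}. \]
This is a martingale, since $Z$ is a simple random walk after $\tau$. For $\sigma\leq\tau$, Bayes' rule gives
\[ \widetilde\Eb\Big|\widetilde\Eb[\Theta_\tau/w\mid\Fscr_\sigma]-\Theta_\sigma\Big|=\frac{1}{\Eb_\Qb w}\,\Eb_\Qb\Big|\Eb_\Qb[\Theta_\tau\mid\Fscr_\sigma]-\Theta_\sigma\Eb_\Qb[w\mid\Fscr_\sigma]\Big|, \]
and \eqref{equation: approximation} follows.

Now let $\sigma\leq\sigma'\leq(\sigma+\eta R^2)\wedge AR^2$ be stopping times. Use the identity $(\alpha'-\alpha)^2=(\alpha'^2-\alpha^2)-2\alpha(\alpha'-\alpha)$, and apply \eqref{equation: approximation} to $f^2$ and to $f$. This gives
\[ \widetilde\Eb\big(f_R(Z_{\sigma'})-f_R(Z_\sigma)\big)^2\leq C_f\,\eta+o(1). \]
By Aldous's criterion~\cite{Ald78}, the processes $f([Z_{\lfloor R^2t\rfloor}])$ are tight. The space $\Mb$ is compact, and our test functions together with the constants span a dense subspace of $C(\Mb)$. Hence $[Z_{\lfloor R^2t\rfloor}]$ is tight in $D_\Mb[0,\infty)$ by~\cite[Theorem~3.9.1]{EK86}.

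The jumps of this process tend to zero in $\Mb$, so every limit point $\xi$ is continuous. By \eqref{equation: approximation} and Taylor's theorem,
\[ f(\xi_t)-\frac1{2d}\int_0^t\sum_{i=1}^d\partial_i^2f(\xi_u)\,du \]
is a martingale for every test function $f$. This martingale problem characterizes Brownian motion with diffusion matrix $\frac1dI_d$. (If $\lambda=\infty$, it does so up to the exit time of every ball, so $\xi$ never reaches the point at infinity.) Since $Z/R$ has steps of size at most $1/R$, the convergence lifts to $\R^d$. Thus $Z_{\lfloor R^2t\rfloor}/R\Rightarrow B(t)$ under $\widetilde\Qb$.

\smallskip
\emph{Step 3: Return to $\Pb$.} Under $\Pb$ we have $X_k=Z_k$ for $k\leq\tau$. By \eqref{equation: tau}, \eqref{equation: domination}, and Step~2, the processes $X_{\lfloor R^2t\rfloor}/R$ are tight. Let $\pi$ be a limit point of their laws, and let $\pi_B$ be the law of $B$. For every continuous function $\Phi$ on path space with $0\leq\Phi\leq1$, \eqref{equation: domination} gives
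\[ \int\Phi\,d\pi\leq C\eta^{-1}\int\Phi\,d\pi_B+C\eta . \]
By approximation this holds for indicators of Borel sets. Letting $\eta\to0$, we see that $\pi$ is absolutely continuous with respect to $\pi_B$.

The steps of $X$ form a stationary sequence, because rotating a circuit by one step and translating it back to the origin is a bijection. So $\pi$ is invariant under the shift $\xi\mapsto\xi(1+\cdot)-\xi(1)$. The measure $\pi_B$ is ergodic for this shift, as Brownian motion has independent increments. An invariant probability measure that is absolutely continuous with respect to an ergodic one equals it. Hence $\pi=\pi_B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: Flory}]
Oriented Hamiltonian cycles of the covering lattice are exactly the circuits of $\T$. A uniform circuit, started at a uniform edge and translated to the origin, has law $\Pb$. The $k$-th point of the lifted cycle is then within distance $1$ of $X_k$.
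\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: infinite}]
The free and wired uniform spanning forests of $\Z^d$ coincide, and their trees are one-ended~\cite{Pem91,BLPS01}. By Rayleigh monotonicity, the probability that the uniform spanning tree of $\T$ contains a given finite set of edges lies between the corresponding probabilities for a wired box and a free box. So this tree converges locally to the forest. Couple them so that the convergence is almost sure.

Deleting an edge of the forest cuts exactly one finite piece off its tree. For large $N$, the same piece is a component of the torus tree with that edge deleted. In both orientations, the edge points into the piece if the piece contains $0$, and out of it otherwise. Hence the torus tree oriented toward $0$ converges locally to the oriented forest.

By Theorem~\ref{theorem: BEST}, the circuit is generated from the torus tree by the same rule that generates $X^\infty$ from the forest. The first $k$ steps depend only on the tree within distance $k$ of $0$. So their law converges for each $k$, and in particular $X^\infty$ almost surely never gets stuck.

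For each $n$, choose $N\geq n$ so large that the first $n^2$ steps of $X$ and $X^\infty$ are within total variation distance $1/n$. Theorem~\ref{theorem: main} along this sequence completes the proof.
\end{proof}

\section{Concluding remarks}\label{section: remarks}

We end with three questions that our arguments leave open.

\subsection{} Theorem~\ref{theorem: main} stops at times of order $N^2$, when the walk has crossed the torus. The lifted path continues for $m$ steps, and $X_m=0$ because every edge is used in both directions.

\begin{problem}
For $d\geq3$, show that $(X_{\lfloor mt\rfloor}/\sqrt m)_{0\leq t\leq1}$ converges to a Brownian bridge with diffusion matrix $\frac1dI_d$.
\end{problem}

\subsection{} Does Theorem~\ref{theorem: main} hold in dimension three if the circuit is conditioned to have the same prescribed mechanism at every vertex? The estimates of \S\ref{section: concentration} hold for any mechanism. However, the rest of the circuit is then no longer a uniform trail given its past, so we lose the identity \eqref{equation: exact}.

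\subsection{} Corollary~\ref{corollary: Flory} concerns an oriented lattice, on which Hamiltonian cycles are encoded by spanning trees. Does the same conclusion hold, with some diffusion constant, for uniform Hamiltonian cycles of the unoriented cubic torus?

\begin{thebibliography}{99}

\bibitem{AEB51} T.~van Aardenne-Ehrenfest and N.~G.~de Bruijn, \emph{Circuits and trees in oriented linear graphs}, Simon Stevin \textbf{28} (1951).

\bibitem{Ald78} D.~Aldous, \emph{Stopping times and tightness}, Ann. Probab. \textbf{6} (1978).

\bibitem{AY14} D.~Aldous and J.~Yu, \emph{Random Eulerian circuits}, Open Problems in Mathematics \textbf{2} (2014).

\bibitem{BLPS01} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm, \emph{Uniform spanning forests}, Ann. Probab. \textbf{29} (2001).

\bibitem{BT17} I.~Benjamini and V.~Tassion, \emph{Homogenization via sprinkling}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017).

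\bibitem{BP26} A.~Bou-Rabee and Y.~Peres, \emph{Eulerian walkers on $\Z^2$ have range exponent $2/3$}, arXiv:2608.23545.

\bibitem{Cha19} S.~H.~Chan, \emph{Rotor walks on transient graphs and the wired spanning forest}, SIAM J. Discrete Math. \textbf{33} (2019).

\bibitem{CGLL21} S.~H.~Chan, L.~Greco, L.~Levine, and P.~Li, \emph{Random walks with local memory}, J. Stat. Phys. \textbf{184} (2021); arXiv:1809.04710.

\bibitem{EK86} S.~N.~Ethier and T.~G.~Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{Flo49} P.~J.~Flory, \emph{The configuration of real polymer chains}, J. Chem. Phys. \textbf{17} (1949).

\bibitem{dG79} P.-G.~de Gennes, \emph{Scaling Concepts in Polymer Physics}, Cornell University Press, 1979.

\bibitem{HLM08} A.~E.~Holroyd, L.~Levine, K.~M\'esz\'aros, Y.~Peres, J.~Propp, and D.~B.~Wilson, \emph{Chip-firing and rotor-routing on directed graphs}, in: In and Out of Equilibrium 2, Birkh\"auser, 2008.

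\bibitem{HP10} A.~E.~Holroyd and J.~Propp, \emph{Rotor walks and Markov chains}, Contemp. Math. \textbf{520} (2010).

\bibitem{Kas63} P.~W.~Kasteleyn, \emph{A soluble self-avoiding walk problem}, Physica \textbf{29} (1963).

\bibitem{Kes86} H.~Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. \textbf{1180}, Springer, 1986.

\bibitem{KT17} G.~Kozma and B.~T\'oth, \emph{Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices}, Ann. Probab. \textbf{45} (2017).

\bibitem{LSW04} G.~F.~Lawler, O.~Schramm, and W.~Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. \textbf{32} (2004).

\bibitem{LBG04} R.~Lua, A.~L.~Borovinskiy, and A.~Y.~Grosberg, \emph{Fractal and statistical properties of large compact polymers: a computational study}, Polymer \textbf{45} (2004).

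\bibitem{NCSOS11} A.~Nahum, J.~T.~Chalker, P.~Serna, M.~Ortu\~no, and A.~M.~Somoza, \emph{3D loop models and the $CP^{n-1}$ sigma model}, Phys. Rev. Lett. \textbf{107} (2011).

\bibitem{Pem91} R.~Pemantle, \emph{Choosing a spanning tree for the integer lattice uniformly}, Ann. Probab. \textbf{19} (1991).

\bibitem{PDDK96} V.~B.~Priezzhev, D.~Dhar, A.~Dhar, and S.~Krishnamurthy, \emph{Eulerian walkers as a model of self-organized criticality}, Phys. Rev. Lett. \textbf{77} (1996).

\bibitem{Tim13} \'A.~Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\end{thebibliography}

\end{document}
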